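# The Weyl functional can diverge at the Yamabe invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akutagawa, Botvinnik, Kobayashi and Seshadri introduced the least Weyl energy $\omega(M)$ needed to approach the Yamabe invariant of a closed manifold $M$, and left open whether it is always finite. We show that it is not. We construct infinitely many closed spin 4-manifolds with Yamabe invariant $8\sqrt3\pi$ on which the $L^2$-norm of the Weyl tensor tends to infinity along every maximizing sequence of conformal classes. We also give an explicit rate. The proof combines instantons with a theorem that finds spherical hypersurfaces from a bound on the Weyl energy.

## 1. Introduction: results and examples

**1.1. The invariant $\omega(M)$.** Let $M$ be a closed 4-manifold, $C$ a conformal class and $g\in C$. The Yamabe constant and the Weyl constant of $C$ are
$$Y_C=\inf_{u\ne0}\frac{E_g(u)}{\|u\|_4^2},\qquad E_g(u)=\int_M(6|du|^2+R_gu^2)\,d\sigma_g,\qquad W_C=\int_M|W_g|^2d\sigma_g .$$
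Here $|W_g|$ is the full tensor norm. The Yamabe invariant is $Y(M)=\sup_CY_C$, and $\{C_i\}$ is a *Yamabe sequence* if $Y_{C_i}\to Y(M)$. Following [ABKS], put
$$\omega(M)=\inf\{\liminf W_{C_i}\ :\ \{C_i\}\text{ is a Yamabe sequence}\}.$$

The main theorem of [ABKS] says that the closure of the set
$$\mathbf K^{\mathsf{YW}}(M)=\{(Y_C,W_C)\}\subset\mathbf R^2$$
meets the *Sobolev line* $y=Y(M)$ exactly in the ray $w\ge\omega(M)$. Whether $\omega(M)$ is always finite is left open in [ABKS, Remark 1.1].

The Yamabe invariant is often not attained. However, the familiar Yamabe sequences degenerate by forming necks, bubbling or collapsing, and they do so with bounded curvature energy. The question is whether such degenerations always suffice.

**1.2. The examples.** Put $Y_*=8\sqrt3\pi=Y(S^4)/\sqrt2$ and $M_0=S^1\times\mathbf{RP}^3$. Let $\gamma$ and $\alpha$ generate the two factors of $\pi_1M_0=\mathbf Z\times\mathbf Z_2$. Let $x_1,\dots,x_k$ be the additional generators of $\pi_1(M_0\#k(S^1\times S^3))$. Define $M_k$ by surgery, with any framings, on $k$ circles in this connected sum that represent the relators of Baumslag [Ba]:
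$$r_j=x_j'\,x_j\,x_j'^{-1}x_j^{-2},\qquad x_j'=\gamma x_j\gamma^{-1}.$$

**Theorem A.** *For every $k\ge1$ the manifold $M_k$ is spin and homology cobordant to $S^1\times\mathbf{RP}^3$, and*
$$Y(M_k)=8\sqrt3\pi,\qquad \omega(M_k)=+\infty .$$
*The manifolds $M_k$ represent infinitely many homotopy types.*

**Corollary B.** *For $k\ge1$ the closure of $\mathbf K^{\mathsf{YW}}(M_k)$ is disjoint from the Sobolev line. No sequence of metrics with bounded $L^2$-norm of curvature approaches the Yamabe invariant of $M_k$.*

**Example.** The proof also shows that product metrics with long circles form a Yamabe sequence on $M_0$. These metrics are conformally flat, so $\omega(M_0)=0$. Thus two homology cobordant manifolds with the same Yamabe invariant can have $\omega=0$ and $\omega=\infty$.

**1.3. General results.** We call a closed, connected, two-sided embedded hypersurface *spherical* if its fundamental group is finite.

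**Definition 1.1.** Let $M$ be a closed connected spin 4-manifold with a primitive class $t\in H^1(M;\mathbf Z)$ and a class $a\in H^1(M;\mathbf Z_2)$. Let $X\to M$ be the double cover defined by $a$. Let $\mathbf C_s$ be the flat line bundle with holonomy $e^{2\pi ist}$. We say that $M$ is of *Hopf type* if:

- **(H1)** $\langle a^3t,[M]\rangle\neq0$ in $\mathbf Z_2$;
- **(H2)** every homomorphism $\pi_1X\to SU(2)$ factors through $t:\pi_1X\to\mathbf Z$;
- **(H3)** $H^2(X;\mathbf C_s)=0$ for all $s\in\mathbf R$.

By (H1), $a$ is neither $0$ nor $t$ mod 2. Hence $X$ is connected and $t$ is primitive on $X$. By (H2) and (H3), both $M$ and $X$ have $b_1=1$, $b_2=0$ and $\chi=0$.

**Theorem C.** *Let $M$ be of Hopf type. Then $Y(M)\le8\sqrt3\pi$. If every spherical hypersurface in $M$ separates, then every conformal class satisfies*
$$Y_C\le 8\sqrt3\pi-\exp\big(-\exp\,(W_C+2)^N\big),$$
*where $N$ is a universal constant.*

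The geometric part of the proof holds on general 4-manifolds. For $b\in H^1(M;\mathbf Z_2)$, let $\lambda_g(b)$ be the lowest eigenvalue of $\nabla^*\nabla$ on the associated flat real line bundle.

**Theorem D.** *There is a universal constant $N_0$ with the following property. Let $K\ge2$, and let $(M,g)$ be a closed connected oriented 4-manifold of unit volume with*
$$0\le R_g\le K,\qquad Y_{[g]}\ge 1/K,\qquad W_{[g]}\le K,\qquad \chi(M)\ge-K .$$
*Suppose that $\lambda_g(b)\le\exp(-\exp K^{N_0})$. Then there is a compact connected domain $\Omega\subset M$ such that:*

1. *every component of $\partial\Omega$ is spherical;*
2. *$b|_\Omega=0$;*
3. *some Lipschitz function $\varphi\not\equiv0$ supported in the interior of $\Omega$ satisfies $\|d\varphi\|_2^2\le K^{-1}\|\varphi\|_2^2$.*

The two theorems fit together as follows. If $Y_C$ is close to $Y_*$, an instanton produces a metric in $C$ for which $\lambda_g(t)$ is very small and $\lambda_g(a)$ is not. If $W_C$ is bounded, Theorem D then gives a domain with spherical boundary on which $t$ mod 2 vanishes and $a$ does not. The topology of $M_k$ excludes such a domain.

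**Remark 1.1.** The rate in Theorem C is unlikely to be sharp. The argument is four-dimensional and uses $Y(M)>0$. It does not decide whether $\omega$ can be infinite in higher dimensions, when $Y(M)\le0$, or when $M$ is simply connected.

**1.4. Earlier work.** In [ABKS], $\omega$ is computed for Kähler surfaces of non-negative Kodaira dimension, using LeBrun's work, and it is finite there. Later results relating Weyl energy and scalar curvature, such as [L, Su], do not to our knowledge address the finiteness of $\omega$.

The new assertions here are the strict inequality in Theorem C, Theorem D, and their consequence $\omega=\infty$. The bound $Y(M)\le Y_*$ and the auxiliary lemmas are proved because we need them. They adapt the following known ideas.

- Bounding Yamabe constants by twisted harmonic spinors is due to Gursky and LeBrun [GL]. See [GKS] for a relation with Yang–Mills energy.
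- Our existence proof for an instanton is an equivariant form of Donaldson's cobordism argument [D1], in the spirit of Furuta [F].
- Obtaining Ricci bounds from a $\sigma_2$-equation follows Chang, Gursky and Yang [CGY].
- The hypersurface argument uses Gromov's $\mu$-bubbles and the bi-Ricci computation of Shen and Ye [SY], in a weighted form similar to [CLMS].

**1.5. The plan of the paper.** Section 2 derives Theorem A from Theorem C. Section 3 contains the gauge theory. Section 4 proves Theorem D, and Section 5 proves Theorem C.

## 2. Proof of Theorem A

**2.1. The topology of $M_k$.** We have
$$G_k=\pi_1M_k=\langle\alpha,\gamma,x_1,\dots,x_k\mid\alpha^2,\ [\alpha,\gamma],\ r_1,\dots,r_k\rangle .$$
Killing the $x_j$ maps $G_k$ onto $Q=\mathbf Z\times\mathbf Z_2$. Let $t$ and $a$ be the classes dual to $\gamma$ and $\alpha$.

**Lemma 2.1.** *The manifold $M_k$ is homology cobordant to $M_0$ and is of Hopf type.*

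*Proof.* The trace $T$ of the construction is a cobordism from $M_0$ to $M_k$ with $k$ one-handles and $k$ two-handles. Over $\mathbf Z[Q]$, the boundary map of $(T,M_0)$ is diagonal. Its entries are the Fox derivatives
$$\partial r_j/\partial x_j=\gamma+1-\gamma-2=-1 .$$
So $(T,M_0)$ is acyclic over $\mathbf Z[Q]$, and by duality so is $(T,M_k)$. Hence $T$ is a homology cobordism for all coefficient systems that factor through $Q$. The spin condition, (H1) and (H3) therefore pass from $M_0$ to $M_k$.

The group $\pi_1X$ is generated by $\gamma$, the $x_j$ and the $\alpha x_j\alpha$. Each generator $x\neq\gamma$ in this list satisfies $x'xx'^{-1}=x^2$, where $x'=\gamma x\gamma^{-1}$. An element of $SU(2)$ that is conjugate to its square has order 1 or 3. So in any representation we have $x^3=x'^3=1$, and
$$x=x'^3xx'^{-3}=x^8=x^2 .$$
Thus $x$ maps to $1$, which proves (H2). $\square$

**Lemma 2.2.** *For $k\ge1$, every spherical hypersurface in $M_k$ separates.*

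*Proof.* Suppose that $Z$ does not separate. Then $Z$ is dual to $\pm t$. The group $G_k$ acts without inversions on the tree dual to the lifts of $Z$. Edge stabilizers are finite, and vertex stabilizers lie in $\ker t$.

Put $x=x_1$. This element has infinite order, because $G_k$ retracts onto $\langle x,\gamma\mid r_1\rangle$, which is an HNN extension of $\langle x,x'\mid x'xx'^{-1}=x^2\rangle$. Since $x$ is conjugate to $x^2$, its translation length is zero. Since edge stabilizers are finite, $x$ and $x^2$ each fix exactly one vertex, and it is the same vertex $v$.

The relation shows that $x'v$ is fixed by $x^2$, so $x'v=v$. But the only vertex fixed by $x'$ is $\gamma v$. Hence $\gamma v=v$, which contradicts $t(\gamma)=1$. $\square$

**2.2. The lower bound.** Let $\mathbf H_c^2$ be the simply connected surface of curvature $-c^2$, and let $S^2$ be the unit sphere. On noncompact manifolds, Yamabe constants are defined using compactly supported functions.

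**Fact 2.1.** (Kobayashi [K]; Ammann, Dahl and Humbert [ADH1, ADH2, ADH3].) *For a closed 4-manifold $M$ we have $Y(M\#(S^1\times S^3))\ge Y(M)$. If $M'$ is obtained from $M$ by surgery on a circle, then*
$$Y(M')\ge\min\Big\{Y(M),\ \inf_{0\le c\le1}Y(\mathbf H^2_c\times S^2)\Big\}.$$

The bound $38.9$ for this infimum in [ADH3] is less than $Y_*$, so we need a better one.

**Lemma 2.3.** *For $0\le c\le1$ we have $Y(\mathbf H_c^2\times S^2)\ge Y_*$.*

*Proof.* First let $c=0$, and let $u=u(x,y)$ be a test function on $\mathbf R^2\times S^2$. For $p\in S^2$ put $\rho(y)=1+\langle p,y\rangle$. By stereographic projection from $-p$, the metric $\frac12dx^2+\rho^{-2}g_{S^2}$ is the Euclidean metric on $\mathbf R^4$. Apply the sharp Sobolev inequality to $\rho u$, and use $\Delta\rho=-2(\rho-1)$. With all integrals taken over $\mathbf R^2\times S^2$, this gives
$$Y_*\Big(\int\rho^2u^4\Big)^{1/2}\le\int 6|d_xu|^2+3\rho^2|d_yu|^2+6\rho(\rho-1)u^2 .$$
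The left side is at least $Y_*\|u\|_4^{-2}\int\rho u^4$. Now average over $p$. The means of $\rho$ and $\rho^2$ are $1$ and $4/3$, so
$$Y_*\|u\|_4^2\le\int6|d_xu|^2+4|d_yu|^2+2u^2\le E(u).$$

For general $c$, symmetrization in the first factor does not increase $E$ and preserves the $L^4$-norm. So we may take $u=u(s,y)$, where $s$ is the area of a centered disk. The squared perimeter of that disk is $4\pi s+c^2s^2$. Therefore the energy is
$$E_c(u)=\int\big(6(4\pi s+c^2s^2)u_s^2+6|d_yu|^2+(2-2c^2)u^2\big)\,ds\,dy=(1-c^2)E_0(u)+c^2E_1(u).$$
The product $\mathbf H_1^2\times S^2$ is conformal to $S^4\setminus S^1$, so $E_1(u)\ge Y(S^4)\|u\|_4^2$. The lemma follows. $\square$

**2.3. Conclusion.** Lifting test functions to $\mathbf R\times S^3$ shows that $Y(\mathbf R\times\mathbf{RP}^3)\ge Y_*$. On a circle of length $L$, choose functions $\beta_1,\beta_2$ supported in arcs, with $\beta_1^2+\beta_2^2=1$ and $|\beta_j'|=O(1/L)$. For the product metric on $M_0$ we get
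$$Y_*\|u\|_4^2\le Y_*\sum_j\|\beta_ju\|_4^2\le\sum_jE(\beta_ju)\le(1+O(L^{-2}))E(u).$$
Hence $Y(M_0)\ge Y_*$. Fact 2.1 and Lemma 2.3 give $Y(M_k)\ge Y_*$. By Lemmas 2.1 and 2.2 and Theorem C, $Y(M_k)=Y_*$ and $\omega(M_k)=\infty$.

Finally, kill $\alpha$ and $\gamma^4$ in $G_k$. The quotient contains, with index four, the free product of $k$ copies of Higman's infinite group [H]. By the theorems of Grushko and Schreier, the rank of $G_k$ tends to infinity with $k$. This proves Theorem A, and Corollary B is immediate. $\square$

## 3. Instantons

In this section $M$ is of Hopf type and $\tau$ is the deck transformation of $X$. Metrics and the spin structure on $X$ are pulled back from $M$.

**3.1. An instanton with invariant density.** Let $E\to X$ be the $SU(2)$-bundle with $c_2=1$. Let $\mathcal B$ be its space of connections modulo gauge, and let $\mathcal M\subset\mathcal B$ be the anti-self-dual moduli space. Its expected dimension is $8-3(1-b_1+b^+)=8$.

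Let $\ell$ be the flat real line bundle associated with $t$ mod 2. The commuting involutions $\tau^*$ and $\kappa:A\mapsto A\otimes\ell$ generate an action of $\Gamma=\mathbf Z_2^2$ on $\mathcal B$. This action preserves $\mathcal M$.

Let $\mathcal G$ be the space of *gluing data*. Its points are isomorphism classes of triples $(A_0,p,\iota)$, where $A_0$ is a flat $SU(2)$-connection, $p\in X$, and $\iota$ is an oriented isometry from the adjoint fiber at $p$ to $\Lambda^+_p$.

By (H2), $A_0$ is determined by its holonomy along a loop at $p$ with $t=1$. Through $\iota$, this holonomy is a unit quaternion in $\mathbf R\oplus\Lambda_p^+$. So $\mathcal G$ is the sphere bundle $S(\mathbf R\oplus\Lambda^+X)$. On it, $\kappa$ acts by $-1$ and $\tau$ acts by its natural lift.

Every flat adjoint bundle has the form $\mathbf R\oplus\mathbf C_s$. By (H3) its second cohomology vanishes, so the gluing construction is unobstructed. The collar theorem then reads as follows.

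**Fact 3.1.** (Uhlenbeck, Taubes, Donaldson; see [D1], [D2] and [DK, §§4.4, 7.2, 8.2].) *For small $\delta>0$, gluing defines a diffeomorphism from $(0,\delta)\times\mathcal G$ onto an open subset of $\mathcal M$. This subset consists of regular points and has compact complement. As the scale tends to zero, the glued instanton converges uniformly, in the Uhlenbeck topology, to the ideal connection $(A_0,p)$.*

The gluing construction involves no choice except that of a radial cut-off function. It therefore commutes with isometries and with tensoring by $\ell$. In particular, the collar is $\Gamma$-equivariant.

**Proposition 3.1.** *For every metric on $M$ there are $A\in\mathcal M$ and $s_0\in\{0,\frac12\}$ with $\tau^*A\cong A\otimes\mathbf C_{s_0}$.*

*Proof.* Since $b_2(X)=0$ and $c_2\neq0$, there are no reducible connections on $E$. The involution $\kappa$ has no fixed points either. Indeed, a fixed connection would become reducible on the double cover of $X$ defined by $\ell$, and that cover has $b_2=0$ by (H3).

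Suppose the proposition is false. Then $\Gamma$ acts freely on an invariant neighborhood $\mathcal U\subset\mathcal B$ of $\mathcal M$. The anti-self-duality equation is a Fredholm section of index 8 over $\mathcal U/\Gamma$. It is transverse on the collar, and the rest of its zero set is compact. Perturb it slightly near this compact set to make it transverse, and truncate the collar. We obtain a compact 8-manifold in $\mathcal U/\Gamma$ whose boundary is
$$\mathcal G/\Gamma=\mathbf P(\mathbf R\oplus\Lambda^+M).$$

The covering $\mathcal U\to\mathcal U/\Gamma$ defines classes $\hat a,\hat x\in H^1(\mathcal U/\Gamma;\mathbf Z_2)$, dual to $\tau^*$ and $\kappa$. On the boundary they restrict to $a$ and to the tautological class of the $\mathbf{RP}^3$-bundle.

The class $t$ also extends. Represent it by a smooth map $\phi:M\to\mathbf R/\mathbf Z$. For a regular value $s$, put $Z_s=\phi^{-1}(s)\subset X$, and lift $\phi$ to $\tilde\phi:X\setminus Z_s\to(s,s+1)$. Define
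$$\Theta(A)=\int_X\tilde\phi\,c_2(A)-CS(A|_{Z_s})\in\mathbf R/\mathbf Z,$$
where $c_2(A)$ is the Chern form and $CS$ is the Chern–Simons invariant. By Stokes' theorem, $\Theta$ does not depend on $s$. It is $\Gamma$-invariant, because $\tau$ preserves $Z_s$ and $\ell$ is trivial on $Z_s$.

By (H2), flat connections are trivial on $Z_s$. Choosing $s\ne\phi(p)$, we see that $\Theta(A)\to\phi(p)$ as $A\to(A_0,p)$. So if we truncate at a small scale, $\Theta$ defines a class $\hat t$ that restricts to $t$ on the boundary. Therefore
$$\langle\hat a^3\,\hat t\,\hat x^3,[\mathcal G/\Gamma]\rangle=\langle a^3t,[M]\rangle\ne0 .$$
This is impossible, since $\mathcal G/\Gamma$ bounds in $\mathcal U/\Gamma$. $\square$

**3.2. Harmonic spinors.** Fix a class $C$ with $Y_C>0$, and let $A$ be as in Proposition 3.1. We normalize the norm of its curvature $F$ by $\int_X|F|^2=8\pi^2$. The function $f=4\sqrt3\,|F|$ descends to $M$, and
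$$\|f\|_{L^2(M)}=Y_* .$$
Under the change $g\mapsto u^2g$, it is replaced by $u^{-2}f$.

Let $D_s$ be the Dirac operator twisted by $E\otimes\mathbf C_s$. The Weitzenböck formula is
$$D_s^2=\nabla^*\nabla+\tfrac14R\ \text{ on }S^+,\qquad D_s^2=\nabla^*\nabla+\tfrac14R+\mathcal F\ \text{ on }S^- .$$
Here $\mathcal F$ is Clifford multiplication by $F$. It is a Hermitian endomorphism of a bundle of rank four, with $\operatorname{tr}\mathcal F=0$ and $\operatorname{tr}\mathcal F^2=4|F|^2$. So its lowest eigenvalue is at least $-\sqrt3|F|$, and its second eigenvalue is at least $-|F|$. Thus
$$\mathcal F+f/4\ge0,\quad\text{and the second eigenvalue of }\mathcal F+f/4\text{ is at least }f/10. \tag{3.1}$$

Since $Y_C>0$, there are no positive harmonic spinors. The index is $-c_2=-1$. So $\ker D_s$ is spanned by one negative spinor $\psi_s$, which we normalize by $\|\psi_s\|_2^2=2$. The function $|\psi_s|$ depends continuously on $s$, and
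$$\tau^*|\psi_s|=|\psi_{s+s_0}|. \tag{3.2}$$

**Proposition 3.2.** *We have $Y(M)\le Y_*$. Moreover, there is a universal constant $c_1>1$ with the following property. If $0<\epsilon<1/c_1$ and $Y_C\ge Y_*-\epsilon$, then $C$ contains a metric $g$ of unit volume with*
$$0<R_g\le c_1,\qquad\lambda_g(a)\ge1/c_1,\qquad\lambda_g(t\bmod2)\le\epsilon^{1/c_1}.$$

*Proof.* Below, $c$ denotes universal constants. We write $O(\epsilon^*)$ for a quantity bounded by a universal constant times a universal positive power of $\epsilon$.

*Step 1: the upper bound.* Start with any metric in $C$. The function $q=|\psi_0|^2+\tau^*|\psi_0|^2$ descends to $M$. Harmonic spinors satisfy the refined Kato inequality $|\nabla\psi|^2\ge\frac43|d|\psi||^2$, and so do their direct sums [GL]. Together with (3.1), this gives for every $\eta>0$
$$\tfrac12\Delta q\ge\frac{|dq|^2}{3(q+\eta)}+\tfrac14(R-f)q .$$
Hence $6\Delta(q+\eta)^{1/3}\ge(R-f)\,q\,(q+\eta)^{-2/3}$. Letting $\eta\to0$, we obtain, in the sense of distributions,
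$$(-6\Delta+R)\,q^{1/3}\le f\,q^{1/3}.$$

Choose a smooth function $V>f$ with $\|V\|_2\le Y_*+\epsilon$. Let $u>0$ be the first eigenfunction of the problem $(-6\Delta+R)u=\nu Vu$. Pairing $u$ with $q^{1/3}$ gives $0<\nu\le1$.

Multiply the metric by $u^2$, normalized to give unit volume, and call the result $g_1$. Rescale $V$ in the same way as $f$. Then $R_{g_1}=\nu V$, and
$$Y_C\le\int R_{g_1}\le\|R_{g_1}\|_2\le Y_*+\epsilon . \tag{3.3}$$
Since $\epsilon$ is arbitrary, $Y(M)\le Y_*$.

Now assume that $Y_C\ge Y_*-\epsilon$, with $\epsilon$ small. Then (3.3) gives $\|R_{g_1}-Y_*\|_2=O(\epsilon^*)$ and $\nu=1-O(\epsilon)$. Also $\|V-f\|_2^2\le\|V\|_2^2-\|f\|_2^2$. Hence $\|f-Y_*\|_2=O(\epsilon^*)$.

*Step 2: bounding the scalar curvature.* Let $L=-6\Delta+R_{g_1}$. The operator $L^{-1}$ preserves positivity and has norm at most $1/Y_C$ from $L^{4/3}$ to $L^4$. Fix a smooth nondecreasing function $\theta$ on $[0,\infty)$ with $\theta(v)=v^3$ near $0$ and $\theta(v)=1$ for $v\ge\frac12$. Put
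$$v_0=L^{-1}Y_*,\qquad v_{j+1}=L^{-1}(Y_*\theta(v_j)).$$
This sequence decreases. Since $\|\theta(v)-1\|_{4/3}\le\operatorname{Vol}\{v<\frac12\}^{3/4}\le8\|v-1\|_4^3$, we have
$$\|v_0-1\|_4=O(\epsilon^*),\qquad\|v_{j+1}-1\|_4\le O(\epsilon^*)+c\|v_j-1\|_4^3 .$$
So the limit $v$ satisfies $\|v-1\|_4=O(\epsilon^*)$. It is a smooth positive solution of $Lv=Y_*\theta(v)$.

The metric $v^2g_1$ has scalar curvature $Y_*\theta(v)/v^3$. Let $g$ be its rescaling to unit volume. Using $|\theta(v)/v-v^2|\le c|v-1|(1+v)$, we find that in the metric $g$
$$0<R\le c,\qquad\|R-Y_*\|_2+\|f-Y_*\|_2=O(\epsilon^*). \tag{3.4}$$
From now on we use this metric.

*Step 3: the spinors are almost parallel.* Let $\xi$ be a section of any Hermitian bundle with connection over $X$. Apply the Yamabe inequality on $M$ to $(|\xi|^2+\tau^*|\xi|^2)^{1/2}$. This gives
$$\|\xi\|_4^2\le c\int_X(|\nabla\xi|^2+R|\xi|^2). \tag{3.5}$$
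The Weitzenböck formula gives
$$\int|\nabla\psi_s|^2+\langle(\mathcal F+f/4)\psi_s,\psi_s\rangle=\tfrac14\int(f-R)|\psi_s|^2\le O(\epsilon^*)\|\psi_s\|_4^2 .$$
By (3.1) and (3.5) we conclude, uniformly in $s$, that
$$\|\psi_s\|_4\le c,\qquad\int|\nabla\psi_s|^2+\langle(\mathcal F+f/4)\psi_s,\psi_s\rangle=O(\epsilon^*). \tag{3.6}$$

Define $p_s\ge0$ on $M$ by $p_s^2=\frac12(|\psi_s|^2+\tau^*|\psi_s|^2)$. Then $\int_Mp_s^2=1$, and
$$(Y_*-\epsilon)\|p_s\|_4^2\le E_g(p_s)=Y_*+O(\epsilon^*).$$
Therefore
$$\|p_s^2-1\|_2^2=\|p_s\|_4^4-1=O(\epsilon^*). \tag{3.7}$$

*Step 4: the bound for $\lambda_g(a)$.* Let $\xi$ be a negative spinor orthogonal to $\psi_s$. Then $\xi=D_s\zeta$ for a positive spinor $\zeta$. By (3.5) and the Weitzenböck formula, $\|\zeta\|_4\le c\|\xi\|_2$. Since $\|\xi\|_2^2=\int\langle D_s\xi,\zeta\rangle$, we get
$$\|\xi\|_2\le c\|D_s\xi\|_{4/3}.$$

Let $\varphi$ be a real function on $X$ with $\tau^*\varphi=-\varphi$. By (3.2), replacing $s$ by $s+s_0$ reverses the sign of $\int\varphi|\psi_s|^2$. So this integral vanishes for some $s$. For that $s$ we may take $\xi=\varphi\psi_s$, and we obtain
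$$\int\varphi^2p_s^2=\|\varphi\psi_s\|_2^2\le c\|d\varphi\|_2^2\|\psi_s\|_4^2\le c\|d\varphi\|_2^2 .$$
By (3.7), the left side is at least $\|\varphi\|_2^2-O(\epsilon^*)\|\varphi\|_4^2$. Using (3.5) to absorb the error, we get $\|\varphi\|_2^2\le c\|d\varphi\|_2^2$. This is the required bound for $\lambda_g(a)$.

*Step 5: the bound for $\lambda_g(t\bmod 2)$.* Apply Step 4 to the odd function $|\psi_s|-\tau^*|\psi_s|$. With (3.6) and (3.7), this gives $\||\psi_s|-1\|_2=O(\epsilon^*)$.

By (3.1), (3.4) and (3.6), the following holds outside a set of volume $O(\epsilon^*)$. The norms of $\psi_0$ and $\psi_{1/4}$ are within $1/10$ of $1$, and their components orthogonal to the lowest eigenvector of $\mathcal F$ have norm at most $1/10$.

Put $\hat\psi_s=\psi_s/\max(1,|\psi_s|)$ and $\xi=\langle\hat\psi_{1/4},\hat\psi_0\rangle$. Then $\xi$ is a section of $\mathbf C_{1/4}$ with $|\xi|\le1$ and $\|\nabla\xi\|_2=O(\epsilon^*)$. Outside the exceptional set, $|\xi|\ge\frac12$. The product $\xi\cdot\tau^*\xi$ descends to a section of $\mathbf C_{1/2}=\ell\otimes\mathbf C$ over $M$. Its Rayleigh quotient is $O(\epsilon^*)$. $\square$

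## 4. Spherical necks

Throughout this section, $(M,g)$ and $K$ are as in Theorem D. The letter $P$ denotes positive quantities bounded by a universal power of $K$. It may change from line to line.

**4.1. A conformal metric with a Ricci bound.** Let $\mathsf A_g=\frac12(\mathrm{Ric}-\frac16Rg)$ be the Schouten tensor. Let $\Gamma_2$ be the cone of symmetric tensors with $\sigma_1>0$ and $\sigma_2>0$. The Chern–Gauss–Bonnet formula reads
$$\int\sigma_2(\mathsf A_g)\,d\sigma_g=2\pi^2\chi(M)-\tfrac1{16}W_{[g]},$$
and the left side is conformally invariant.

**Lemma 4.1.** *There is a smooth metric $h=e^{2w}g$ with*
$$w\ge0,\qquad\mathrm{Ric}_h\ge-3h,\qquad\mathrm{Vol}_h(M)+\int e^{2w}|dw|_g^2\,d\sigma_g\le P .$$

*Proof.* For $0\le s\le1$, consider the equation $\sigma_2(B)=1$ with $B\in\Gamma_2$, where
$$B=s\mathsf A_g-\nabla^2w+dw\otimes dw-\tfrac12|dw|^2g+(\tfrac12e^{2w}-K)g .$$
All traces and derivatives are taken with respect to $g$. At $s=0$ there is a constant solution. The linearization is invertible by the maximum principle, because $B$ increases with the undifferentiated $w$. It remains to find a priori estimates. Their constants $c$ may depend on $g$ and $K$.

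At a maximum of $w$ we have $B\ge s\mathsf A_g+(\frac12e^{2w}-K)g$. This bounds $w$ from above. At a minimum we have $0<\operatorname{tr}B\le K/6+2e^{2w}-4K$. Hence $w\ge0$.

For the derivative estimate we follow Chen [C]. Put $v=-w$ and $H=\Delta v+|dv|^2$. Since $|B|\le\operatorname{tr}B$, wherever $H\ge1$ we have
$$|dv|^2+|\nabla^2v|\le cH,\qquad H\le4|\nabla^2v|+c .$$
Let $F^{ij}$ be the derivative of $\sigma_2^{1/2}$ at $B$. Put $\mathcal T=\sum F^{ii}$ and $\mathcal D=\Delta+2\nabla_{\nabla v}$. By concavity, $F^{ij}\mathcal DB_{ij}\ge0$.

At a maximum of $H$ with $H\ge1$, we have $\mathcal D(dv)=dH+\mathrm{Ric}(\nabla v,\cdot)=O(H^{1/2})$. So at that point
$$\mathcal D(v_iv_j)=2v_{ik}v_{jk}+O(H),\qquad \mathcal D(\tfrac12|dv|^2)=|\nabla^2v|^2+O(H).$$
Commuting derivatives, we obtain
$$0\ge F^{ij}H_{ij}\ge F^{ij}(\mathcal Dv_{ij}+2v_{ik}v_{jk})-c\mathcal TH\ge\mathcal T(|\nabla^2v|^2-cH).$$
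Thus $H\le c$, and $w$ is bounded in $C^2$. The Evans–Krylov and Schauder estimates now give a smooth solution at $s=1$.

For this solution, $\mathsf A_h=B+Kg-\frac12h$. Every $B\in\Gamma_2$ satisfies $2B+(\operatorname{tr}B)g\ge0$. Since $\mathrm{Ric}_h=2\mathsf A_h+(\operatorname{tr}_h\mathsf A_h)h$, it follows that $\mathrm{Ric}_h\ge-3h$.

Finally put $\beta=\frac12e^{2w}-K$. The equation becomes
$$1=\sigma_2(g^{-1}\mathsf A_h)+3\beta\big(\tfrac16R_g-\Delta w-|dw|^2\big)+6\beta^2 .$$
Integrating with respect to $g$ gives
$$1=2\pi^2\chi(M)-\tfrac1{16}W_{[g]}+\tfrac12\int\beta R_g+3\int(\tfrac12e^{2w}+K)|dw|^2+6\int\beta^2 .$$
Since $\beta R_g\ge-K^2$, the last two integrals are at most $P$. This proves the lemma. $\square$

**4.2. Spherical hypersurfaces in a thin annulus.** We use two known results.

**Fact 4.1.** (Gromov; see [CL].) *Let $u>0$ and $\rho$ be smooth functions on a closed oriented Riemannian 4-manifold. Suppose that $\pm2\pi$ are regular values in the range of $\rho$. Put $\mu=-\tan(\rho/4)$ on $\{|\rho|<2\pi\}$. Then there is a smooth compact domain $D$ with*
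$$\{\rho\le-2\pi\}\subset\operatorname{int}D,\qquad D\subset\{\rho<2\pi\},$$
*whose boundary is a stable critical point of $\int_{\partial D}u-\int_D\mu u$. The second integral is defined up to an additive constant.*

**Fact 4.2.** ([AX]; compare [SY].) *Let $Z$ be a closed connected Riemannian 3-manifold, and let $\mathrm{Ric}_{\min}$ be the least eigenvalue of its Ricci tensor. If $-\frac43\Delta+\mathrm{Ric}_{\min}$ is a positive operator, then $\pi_1Z$ is finite.*

**Lemma 4.2.** *Let $h\in[g]$ satisfy $\mathrm{Ric}_h\ge-3h$, and let $d$ be the $h$-distance from a point. Suppose that $r>0$, that $d$ takes the value $r+20$, and that*
$$\int_{\{r\le d<r+20\}}(1+|W_h|^2)\,d\sigma_h\le(100K)^{-2}.$$
*Then there is a compact connected domain $\Omega$ with spherical boundary components such that $\{d\le r+2\}\subset\Omega\subset\{d<r+20\}$.*

*Proof.* All quantities refer to $h$. Choose a smooth function $\rho$ with $|\rho-(d-r-10)|\le\frac12$ and $|d\rho|\le2$, having $\pm2\pi$ as regular values. Then $|d\mu|\le\frac12(1+\mu^2)$.

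By the hypothesis, there is a smooth function $V\ge0$ with $V\ge4+|W|$ on $\{|\rho|\le2\pi\}$ and $\|V\|_2<1/(6K)$. Since $Y_{[h]}\ge1/K$, the operator $-\Delta+R/6-V$ is positive. So its first eigenfunction $u>0$ satisfies
$$R/6-\Delta u/u\ge V .$$

Take $D$ as in Fact 4.1. Let $Z$ be a component of $\partial D$, with outer normal $n$, second fundamental form $\mathrm{II}$ and mean curvature $H$. Put $z=\log u$. The first variation formula gives $H+z_n=\mu$. Stability gives, for all $\varphi$,
$$\int_Zu\Big(|d\varphi|^2-\big(|\mathrm{II}|^2+\mathrm{Ric}_{nn}-\nabla^2z(n,n)+\mu_n\big)\varphi^2\Big)\ge0 .$$
We have
$$\nabla^2z(n,n)=\Delta u/u-|d_Zz|^2-z_n^2-\Delta_Zz-Hz_n .$$
Substitute $\varphi=u^{-1/2}\psi$ and integrate by parts. The terms containing tangential derivatives add up to
$$|d\psi|^2+\psi\langle d\psi,d_Zz\rangle-\tfrac34\psi^2|d_Zz|^2\le\tfrac43|d\psi|^2 .$$
Thus
$$\tfrac43\int_Z|d\psi|^2\ge\int_Z\big(|\mathrm{II}|^2+\mathrm{Ric}_{nn}-\Delta u/u+z_n^2+Hz_n-|d\mu|\big)\psi^2. \tag{4.1}$$

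Let $e$ be a unit vector tangent to $Z$. The Gauss equation gives
$$\mathrm{Ric}_Z(e,e)+\mathrm{Ric}_{nn}=\tfrac12(\mathrm{Ric}_{ee}+\mathrm{Ric}_{nn})+\tfrac16R-W_{enen}+H\,\mathrm{II}_{ee}-|\mathrm{II}(e,\cdot)|^2 .$$
We also have
$$|\mathrm{II}|^2-|\mathrm{II}(e,\cdot)|^2+H\,\mathrm{II}_{ee}\ge\tfrac12(H-\mathrm{II}_{ee})^2+H\,\mathrm{II}_{ee}\ge\tfrac12H^2,$$
and $\frac12H^2+Hz_n+z_n^2\ge\frac12\mu^2$. Add $\int_Z\mathrm{Ric}_{\min}\psi^2$ to both sides of (4.1). We obtain
$$\int_Z\tfrac43|d\psi|^2+\mathrm{Ric}_{\min}\psi^2\ge\int_Z\big(-3+V-|W|+\tfrac12\mu^2-|d\mu|\big)\psi^2\ge\tfrac12\int_Z\psi^2 .$$
By Fact 4.2, $Z$ is spherical. Let $\Omega$ be the component of $D$ that contains $\{d\le r+2\}$. $\square$

**4.3. Proof of Theorem D.** Take $h=e^{2w}g$ from Lemma 4.1. Balls and distances refer to $h$. Put $\delta=\exp(-\exp K^{N_0})$.

*Step 1: a ball on which the eigensection is not small.* Let $\xi_0$ be a first eigensection of the line bundle of $b$, with $\|\xi_0\|_2=1$ in the metric $g$. The Yamabe inequality gives $\|\xi_0\|_4\le P$. Put $\xi=\xi_0/\max(1,|\xi_0|)$. Since $|\xi_0|^2\le|\xi|(1+|\xi_0|^2)$, we get
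$$|\xi|\le1,\qquad\int|\xi|^4d\sigma_g\ge1/P,\qquad\int|\nabla\xi|_g^2\,d\sigma_g\le\delta .$$

Choose a maximal 1-separated set $\{p_j\}$. Let $\beta_j$ be a 1-Lipschitz function with values in $[0,1]$, equal to $1$ on $B(p_j,1)$ and to $0$ outside $B(p_j,2)$. By the Bishop–Gromov inequality, the balls $B(p_j,2)$ have universally bounded overlap.

Put $m_j=\int\beta_j^4|\xi|^4d\sigma_g$. Since $|d\beta_j|_g^2\le e^{2w}$, the Yamabe inequality gives
$$\sum_jm_j^{1/2}\le K\sum_jE_g(\beta_j|\xi|)\le P\int(e^{2w}+|\nabla\xi|_g^2)\,d\sigma_g\le P .$$
On the other hand, $\sum m_j\ge1/P$. So there is a point $p$ with
$$m:=\int_{B(p,2)}|\xi|^4d\sigma_g\ge1/P. \tag{4.2}$$

*Step 2: a thin annulus.* Let $d$ be the distance from $p$. We have $\int_M(1+|W_h|^2)d\sigma_h\le P$. By the pigeonhole principle, there is $r$ with $20\le r\le P$ such that
$$\int_{\{r\le d<r+20\}}(1+|W_h|^2)\,d\sigma_h\le\Big(\frac m{100K}\Big)^2. \tag{4.3}$$

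*Step 3: $b$ vanishes on $B(p,r+20)$.* Suppose that it does not. Then $b$ is nonzero on a loop at $p$ of length less than $2r+41$. So in the double cover defined by $b$, some ball of radius $2r+43$ contains the whole preimage of $B(p,2)$.

On a ball of radius $r'$ in a complete 4-manifold with $\mathrm{Ric}\ge-3$, the Neumann–Poincaré inequality holds with constant $e^{c(1+r')}$, where $c$ is universal [Bu]. A section $\zeta$ of our line bundle lifts to an odd function. Subtracting a constant from an odd function does not decrease its $L^2$-norm on the preimage of $B(p,2)$. Hence
$$\int_{B(p,2)}|\zeta|^2d\sigma_h\le e^P\int_M|\nabla\zeta|_h^2\,d\sigma_h. \tag{4.4}$$

For large $L$, take $\zeta=\beta\xi$ with $\beta=\min(1,(2-w/L)_+)$. The set $\{w>L\}$ has $g$-volume at most $Pe^{-4L}$. Suppose this is at most $m/2$. Since $w\ge0$, (4.2) shows that the left side of (4.4) is at least $m/2$. By Lemma 4.1,
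$$\int_M|\nabla\zeta|_h^2\,d\sigma_h=\int_Me^{2w}|\nabla\zeta|_g^2\,d\sigma_g\le2e^{4L}\delta+PL^{-2}.$$
Choose $L=\exp K^{N_1}$, with $N_1$ a large universal constant, and then choose $N_0$ sufficiently large compared with $N_1$. The right side of (4.4) is then less than $m/2$, a contradiction.

*Step 4: the domain.* If $B(p,r+20)=M$, take $\Omega=M$ and $\varphi=1$. Otherwise take $\Omega$ from Lemma 4.2, which applies by (4.3) since $m\le1$. Properties 1 and 2 then hold.

Put $\varphi=\min(1,(r+1-d)_+)$. By (4.2), $\int\varphi^2d\sigma_g\ge m$. By Hölder's inequality, conformal invariance and (4.3),
$$\int|d\varphi|_g^2\,d\sigma_g\le\Big(\int|d\varphi|_h^4\,d\sigma_h\Big)^{1/2}\le\frac mK .$$
This is property 3. $\square$

## 5. Proof of Theorem C

We first need a topological observation.

**Lemma 5.1.** *Let $M$ be of Hopf type, and suppose that all its spherical hypersurfaces separate. Let $\Omega\subset M$ be a compact connected domain with spherical boundary components. If $t$ mod 2 vanishes on $\Omega$, then so does $a$.*

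*Proof.* Each component $Z_j$ of $\partial\Omega$ is a separating rational homology sphere. Since $b_1(M)=1$ and $b_2(M)=0$, the Mayer–Vietoris sequence shows that one side $B_j$ of $Z_j$ has $b_1=b_2=0$. By duality it also has $b_3=0$. So $\chi(B_j)=1$ and $t|_{B_j}=0$.

The preimage $\tilde B_j\subset X$ has Euler characteristic 2. Its boundary consists of rational homology spheres and $b_2(X)=0$, so $b_2(\tilde B_j)=0$. If $\tilde B_j$ were connected, its Euler characteristic would be $1-b_1-b_3\le1$. Therefore $\tilde B_j$ is disconnected, which means that $a|_{B_j}=0$.

If $\Omega$ lies in some $B_j$, we are done. Otherwise $M$ is obtained from $\Omega$ by attaching the disjoint pieces $B_j$ along the connected hypersurfaces $Z_j$. The class $t$ mod 2 vanishes on every piece, and hence on $M$. This contradicts (H1). $\square$

**Proof of Theorem C.** The bound $Y(M)\le Y_*$ is part of Proposition 3.2. Assume now that all spherical hypersurfaces separate, and suppose that a class $C$ satisfies
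$$Y_C>Y_*-\epsilon,\qquad\epsilon=\exp\big(-\exp\,(W_C+2)^N\big).$$

Put $K=W_C+2c_1$. If the universal constant $N$ is large enough, then $\epsilon<1/c_1$ and
$$\epsilon^{1/c_1}\le\exp(-\exp K^{N_0}).$$
So the metric $g$ of Proposition 3.2 satisfies the hypotheses of Theorem D with $b=t$ mod 2. Let $\Omega$ and $\varphi$ be the resulting domain and function.

By Lemma 5.1, the line bundle of $a$ is trivial over $\Omega$. We may therefore regard $\varphi$ as a section of this bundle over $M$. This gives
$$\lambda_g(a)\le1/K<1/c_1,$$
which contradicts Proposition 3.2. $\square$
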